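\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Spanning cycles and trees in pseudorandom directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

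\begin{abstract}
We show that an $n$-vertex digraph contains every orientation of a Hamilton cycle, and every bounded-degree oriented spanning tree, if its degrees have order $d\geq C\log n$ and it satisfies the expander mixing lemma with a small constant spectral ratio. This gives a deterministic criterion for the universality which Montgomery proved for oriented cycles in random digraphs, and it applies within a constant factor of the threshold. We also count the copies, and prove the same results for loose Hamilton cycles and loose spanning trees in directed hypergraphs of logarithmic degree. The proof uses neither rotations nor absorption. We write a weighted count of the copies as a complex Gaussian integral, and show that this integral is not zero.
\end{abstract}

\section{Introduction}

The binomial random digraph $D(n,p)$ acquires a directed Hamilton cycle when $p$ is about $\log n/n$. This was shown by McDiarmid~\cite{McD}, through a coupling with the undirected random graph, and in a sharper form by Frieze~\cite{Frieze}. An $n$-vertex cycle has exponentially many other orientations. Ferber and Long~\cite{FL} observed that the coupling applies to any one of them. Montgomery~\cite{Mcyc} then proved that, with high probability, they are all present in the random digraph process once every vertex has an in-neighbour and an out-neighbour.

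It is natural to ask which properties of a random graph are responsible for such results. For undirected Hamilton cycles, the answer is expansion. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} proved that a $d$-regular graph is Hamiltonian if its non-trivial eigenvalues have modulus at most $d/C$, for a large constant $C$. When $d$ is polylogarithmic, a much smaller spectral gap suffices, by work of Brada\v{c} and Janzer~\cite{BJ} and M\"uyesser~\cite{Muy}. Alon, Krivelevich and Sudakov~\cite{AKS} raised the corresponding problem for bounded-degree spanning trees, which Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} embedded when the eigenvalues are at most $d/(C\log^3n)$ in modulus. In digraphs of polylogarithmic degree, Ferber, Nenadov, Noever, Peter and \v{S}kori\'c~\cite{FNNPS} gave a pseudorandom condition for a consistently directed Hamilton cycle.

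General orientations are harder, since rotating a path, or reordering its segments, destroys its pattern of directions. Montgomery~\cite[Section~2.2]{Mcyc} raises the possibility of a pseudorandom condition which holds in $D(n,C\log n/n)$ and forces every oriented Hamilton cycle. He regards this as a difficult problem, and his proof avoids it by combining pseudorandomness with fresh random edges. We show that the usual mixing condition is enough, and that it forces every bounded-degree oriented spanning tree as well. Below, $e(A,B)$ is the number of edges directed from $A$ to $B$.

\begin{theorem}\label{thm:digraph}
For each $\eps\in(0,1)$ and $\Delta\geq 2$, there are $\lambda>0$ and $n_0$ with the following property. Let $n\geq n_0$ and $d\geq\lambda^{-1}\log n$. Let $D$ be an $n$-vertex digraph whose in- and out-degrees all lie between $\eps d$ and $d/\eps$, and in which
\begin{equation}\label{eq:mix}
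\Big|e(A,B)-\frac dn|A||B|\Big|\leq\lambda d\max\{|A|,|B|\}\qquad\text{for all }A,B\subset V(D).
\end{equation}
Then $D$ contains every $n$-vertex oriented cycle and every $n$-vertex oriented tree with maximum degree at most $\Delta$. Moreover, each such cycle or tree $H$ has at least $(1-\eps)^n\,n!\,(d/n)^{e(H)}$ embeddings into $D$.
\end{theorem}

Condition \eqref{eq:mix} holds in every $d$-regular digraph whose second singular value is at most $\lambda d$. It also holds in random digraphs, even after some edges are deleted, which gives the following.

\begin{theorem}\label{thm:random}
For each $\eps\in(0,1)$ and $\Delta\geq2$, there are $C,c>0$ such that, if $p\geq C\log n/n$, then $D(n,p)$ has the following property with high probability. If at most $cpn^2$ edges are deleted, leaving all in- and out-degrees at least $\eps pn$, then the remaining digraph satisfies the conclusion of Theorem~\ref{thm:digraph} with $d=pn$.
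\end{theorem}

The bound on $p$ is optimal up to the value of $C$. In undirected random graphs, universality for bounded-degree trees is due to Montgomery~\cite{Mtree} (see also Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ}). McDiarmid's coupling transfers this to one oriented tree at a time, but not to all of them together. Ferber and Long~\cite{FL} counted the copies of a single oriented Hamilton cycle for slightly larger $p$.

Our proof works equally well for hypergraphs. A \emph{directed $k$-graph} has as its edges ordered $k$-tuples of distinct vertices, and $e(A_1,\dots,A_k)$ denotes the number of edges in $A_1\times\dots\times A_k$.

\begin{defn}\label{def:pseud}
An $n$-vertex directed $k$-graph is \emph{$(d,\eps,\lambda)$-pseudorandom} if the following hold for all distinct $i,j\in[k]$.
\begin{enumerate}[label=(\roman*)]
\item Each vertex is the $i$th vertex of between $\eps d$ and $d/\eps$ edges.
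\item For all vertices $u,v$, at most $\lambda d/\log n$ edges have $i$th vertex $u$ and $j$th vertex $v$.
\item For all vertex sets $A_1,\dots,A_k$, we have $\big|e(A_1,\dots,A_k)-dn^{1-k}\prod_l|A_l|\big|\leq\lambda d\max\{|A_i|,|A_j|\}$.
\end{enumerate}
\end{defn}

The \emph{incidence graph} of $H$ is the bipartite graph joining each edge of $H$ to its vertices. Let $\cH_k(n,\Delta,\eps)$ be the set of $n$-vertex directed $k$-graphs $H$ with maximum degree at most $\Delta$ such that each component of the incidence graph has at most one cycle, and each such cycle passes through at least $\eps\log n$ edges of $H$. This includes loose Hamilton cycles and bounded-degree loose spanning forests, with the vertices of each edge ordered arbitrarily.

\begin{theorem}\label{thm:hyper}
For each $\eps\in(0,1)$ and $k,\Delta\geq2$, there are $\lambda>0$ and $n_0$ with the following property. If $n\geq n_0$, $d>0$, and $D$ is an $n$-vertex $(d,\eps,\lambda)$-pseudorandom directed $k$-graph, then each $H\in\cH_k(n,\Delta,\eps)$ has at least $(1-\eps)^n\,n!\,(dn^{1-k})^{e(H)}$ embeddings into $D$.
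\end{theorem}

Loose Hamilton cycles were found in dense quasirandom hypergraphs by Lenz, Mubayi and Mycroft~\cite{LMM}, and in sparser ones by H\`an, Han and Morris~\cite{HHM}. These results need no upper bounds on degrees or codegrees, but their mixing conditions force the degrees to be polynomial in $n$. In contrast, a random $k$-graph satisfies Definition~\ref{def:pseud} once its degrees exceed $C\log n$ (see Section~\ref{sec:random}). This is the optimal order, as in the theorem of Johansson, Kahn and Vu~\cite{JKV} on perfect matchings.

Our constants are far from sharp, so we do not recover the hitting time result of~\cite{Mcyc}. We also leave open whether Theorem~\ref{thm:digraph} holds when $d$ is a large constant.

In Section~\ref{sec:prelim} we sketch the method and state our main technical result, Theorem~\ref{thm:main}. We prove it in Section~\ref{sec:main}, and deduce the theorems above in Section~\ref{sec:deduce}.

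\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Our host has vertex set $[n]$. A \emph{slot} is a pair $(i,v)\in[k]\times[n]$, and a tuple $\bv=(v_1,\dots,v_k)$ \emph{contains} the slots $(i,v_i)$, $i\in[k]$. For a function $f$ on $[n]$, we let $\av f=\frac1n\sum_vf(v)$. We write $(n)_j=n(n-1)\cdots(n-j+1)$ and $\ii=\sqrt{-1}$.

For complex vectors, $|u|$ is the Euclidean norm and $u\cdot u'=\sum_ju_ju_j'$, with no conjugation. Lipschitz constants refer to Euclidean norms. The terms `smooth' and `$C^1$' are meant in the real sense, and $\partial_\xi f(z)$ is the derivative of $f(z+t\xi)$ in the real variable $t$ at $0$.

Constants implicit in $O(\cdot)$ depend only on $k$ and $\Delta$. We write $a\ll b$ to mean that $a>0$ is sufficiently small in terms of $b$. Logarithms are natural.

\subsection{Proof overview}
We count embeddings of $H$, allowing each edge of the host a complex weight. If the weighted count is non-zero, then an embedding exists. There are four steps.

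\begin{enumerate}[label=\textbf{\Alph*}]
\item We give the host vertices bounded complex weights $x_v$, which are holomorphic functions of a Gaussian vector $Z$. They are chosen so that every non-injective term in a sum over maps has expectation $0$. The count then has the form $\E g(Z)$, where $g$ involves no injectivity constraint.
\item As $H$ is nearly a forest, $g$ can be computed by passing messages along $H$. This gives $g\approx\exp(L)$. Where all messages are small, $L$ has small partial derivatives and a Hessian with small operator norm. Where some are large, we damp the weights of the vertices involved, at the cost of a constant factor for each such vertex.
\item The phase of $\exp(L(Z))$ may still fluctuate greatly. We reveal $Z$ gradually, adding a complex drift equal to the conditional expectation of the final gradient of $L$. This moves the contour of integration to one on which the integrand, relative to Gaussian measure, is almost constant.
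\item We use a fixed point theorem to choose the edge weights so that, on the new contour, every message has a small mean. By concentration, the messages are then likely to be small at all $n$ vertices. Only here do we need the degrees to be logarithmic.
\end{enumerate}

Several ingredients have precedents. Eberhard, Manners and Mrazovi\'c~\cite{EMM} counted transversals in quasirandom Latin squares analytically. Bounded random multipliers were used to extract the multilinear part of a polynomial by Ortega-Cerd\`a, Ouna\"ies and Seip~\cite{OOS}. Step~\textbf{B} uses the Bethe free energy (see~\cite{YFW}) and the loop series of Chertkov and Chernyak~\cite{CC}. The drift in Step~\textbf{C} is a complex, discrete-time analogue of F\"ollmer's drift (see~\cite{Lehec}). Deforming a contour to remove an oscillating phase is a familiar idea in mathematical physics, for example in the work of Sj\"ostrand and Wang~\cite{SW} (see also~\cite{ABBW}).

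\subsection{Pseudorandom weightings and our main technical theorem}
We work with edge weights normalised so that each degree is close to $1$.

\begin{defn}
A function $P:[n]^k\to[0,\infty)$ is a \emph{$\lambda$-pseudorandom weighting} if it vanishes on tuples with a repeated entry and the following hold.
\begin{enumerate}[label=\textbf{A\arabic*}]
\item The tuples containing any one slot have total weight between $1-\lambda$ and $1+\lambda$.\label{A1}
\item The tuples containing any two distinct slots have total weight at most $\lambda/\log n$.\label{A2}
\item For all $A_1,\dots,A_k\subset[n]$ and $i\neq j$, the total weight of $A_1\times\dots\times A_k$ differs from $n^{1-k}\prod_l|A_l|$ by at most $\lambda\max\{|A_i|,|A_j|\}$.\label{A3}
\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:main}
Let $1/n\ll\lambda\ll\eps,1/k,1/\Delta$. Let $P$ be a $\lambda$-pseudorandom weighting of $[n]^k$ and let $H\in\cH_k(n,\Delta,\eps)$. Then, for a uniformly random bijection $\sigma:V(H)\to[n]$,
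\[
\E\prod_{e\in E(H)}n^{k-1}P(\sigma(e))\geq\exp(-\eps n).
\]
\end{theorem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
We state three component results in Section~\ref{sec:comp} and combine them in Section~\ref{sec:combine}. Their proofs occupy Sections~\ref{sec:inj}--\ref{sec:tune}.

\subsection{Components of the proof of Theorem~\ref{thm:main}}\label{sec:comp}
Let $m=3n$. For the absolute constant $r$ in the next lemma, let
\[
\cS=\{z\in\CC^m:\|\Im z\|_\infty<r\},\qquad
\cT=\{z\in\CC^m:\Im z\in(-2r,\infty)^n\times(-2r,2r)^{2n}\}.
\]

\medskip\noindent\textbf{3.1.1 Step A.} The vertex weights are constructed in Section~\ref{sec:inj}.

\begin{lemma}\label{lem:inj}
There are absolute constants $r\in(0,1)$ and $C_0$ such that, for each $n$, there are holomorphic functions $x_1,\dots,x_n$ on $\cT$, bounded by $C_0$, with the following properties.
\begin{enumerate}[label=\textup{\textbf{B\arabic*}}]
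\item Let $Z$ be a standard Gaussian vector in $\R^m$ and let $j\leq n$. Then $\E\,x_{v_1}(Z)\cdots x_{v_j}(Z)$ equals $n^j/(n)_j$ if $v_1,\dots,v_j$ are distinct, and $0$ otherwise.\label{B1}
\item If $h\in[0,\infty)^n\times\{0\}^{2n}$, then $x_v(z+\ii h)=\exp(-h_v)x_v(z)$.\label{B2}
\item On $\cS$, the matrix $(\partial x_v/\partial z_j)$ has absolute row and column sums at most $C_0$. So does the Hessian of $\sum_vf_vx_v$, for any constants $f_v$ with $|f_v|\leq1$.\label{B3}
\end{enumerate}
\end{lemma}

\medskip\noindent\textbf{3.1.2 Step C.} In the following definition, $L$ is an approximate logarithm of $g$, and $F$ is an approximate gradient of $L$. The vector $h$ is the damping, and $b$ measures the errors.

\begin{defn}
Let $g$ be bounded and holomorphic on $\cT$. An \emph{$\eta$-model} for $g$ consists of bounded $C^1$ maps $L:\cS\to\CC$, $F:\cS\to\CC^m$ and $h:\cS\to[0,\infty)^n\times\{0\}^{2n}$, and a bounded map $b:\cS\to[0,\infty)$, such that the following hold throughout $\cS$.
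\begin{enumerate}[label=\textbf{C\arabic*}]
\item $F$ is $\frac14$-Lipschitz and $\|F(z)\|_\infty\leq r/2$.\label{C1}
\item $b$ is $\eta$-Lipschitz, and $|\partial_\xi L(z)-F(z)\cdot\xi|\leq b(z)|\xi|$ for each $\xi\in\CC^m$.\label{C2}
\item $h$ is $1$-Lipschitz, $|h(z)|\leq b(z)$, and $h(z)$ has at most $b(z)^2$ non-zero entries.\label{C3}
\item $|g(z+\ii h(z))\exp(-L(z))-1|\leq\eta$.\label{C4}
\end{enumerate}
\end{defn}

Let $N=m^2$ and $\tau=1/N$. Let $G=(G_1,\dots,G_N)$ consist of independent standard Gaussian vectors in $\R^m$, and let $Z=\sqrt\tau\sum_jG_j$. We prove the next lemma in Section~\ref{sec:contour}.

\begin{lemma}\label{lem:contour}
There is an absolute constant $\eta>0$ with the following property for $n\geq1/\eta$. To each $C^1$ map $F$ satisfying \ref{C1} we can associate a random point $X_F=X_F(G)\in\cS$ so that the following hold.
\begin{enumerate}[label=\textup{\textbf{D\arabic*}}]
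\item $X_F$ is a $\frac32$-Lipschitz $C^1$ function of $G$, and $\|X_F-Z\|_\infty\leq\sup_z\|F(z)\|_\infty$.\label{D1}
\item If a sequence of such maps $F'$ converges pointwise to $F$, then $X_{F'}\to X_F$ for each $G$.\label{D2}
\item If $(L,F,h,b)$ is an $\eta$-model for $g$ and $\P(b(X_F)=0)\geq1/2$, then\label{D3}
\[
|\E g(Z)|\geq\tfrac12\exp\big(-\sup|L|-\sup|F|^2\big).
\]
\end{enumerate}
\end{lemma}

\medskip\noindent\textbf{3.1.3 Steps B and D.} Given $P$, $H$ and functions $\theta_e:[n]^k\to\CC$ for $e\in E(H)$, let $U_e=n^{k-1}P(1+\theta_e)-1$. For $x\in\CC^n$, let
\begin{equation}\label{eq:Xi}
\Xi(x)=\sum_{E'\subset E(H)}\ \sum_{\phi:V(E')\to[n]}\ \prod_{a\in V(E')}\frac{x_{\phi(a)}}n\prod_{e\in E'}U_e(\phi(e)),
\end{equation}
where $V(E')$ is the set of vertices covered by $E'$ and $\phi$ ranges over all maps. The following is proved in Sections~\ref{sec:alg}--\ref{sec:tune}.

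\begin{lemma}\label{lem:model}
Let $1/n\ll\lambda\ll\gamma\ll\eta,\eps,1/k,1/\Delta$. Let $P$ and $H$ be as in Theorem~\ref{thm:main}, with $E(H)\neq\emptyset$. Then there are functions $\theta_e$ with $|\theta_e|\leq\gamma$ for which $g(z)=\Xi(x(z))$ has an $\eta$-model $(L,F,h,b)$ with $|L|=O(\gamma n)$, $\|F\|_\infty\leq\gamma$ and $\P(b(X_F)=0)\geq1/2$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:combine}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $H$ has an edge. Take $\eta$ from Lemma~\ref{lem:contour}, and take $\gamma$, $\theta_e$ and $g$ as in Lemma~\ref{lem:model}. By \ref{B1}, the term of $\Xi(x(Z))$ indexed by $E'$ has expectation equal to the average of $\prod_{e\in E'}U_e(\phi(e))$ over injective maps $\phi$. Therefore,
\[
\E g(Z)=\E\prod_e\big(1+U_e(\sigma(e))\big).
\]
Since $|1+U_e|\leq(1+\gamma)n^{k-1}P$ and $e(H)\leq\Delta n$, \ref{D3} gives
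\[
\E\prod_en^{k-1}P(\sigma(e))\geq(1+\gamma)^{-\Delta n}|\E g(Z)|\geq\exp(-O(\gamma n))\geq\exp(-\eps n).\qedhere
\]
\end{proof}

\subsection{Detecting injective maps}\label{sec:inj}
We use the following case of Szeg\H{o}'s composition theorem (see~\cite[Section~16]{Marden}).

\begin{theorem}\label{thm:szego}
If $\sum_j\binom nja_jt^j$ has degree $n$ and all its zeros have modulus at most $R$, then all zeros of $\sum_j\binom nja_j^2t^j$ have modulus at most $R^2$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:inj}]
The map $t\mapsto(t+\frac12\sin t)/2\pi$ is a bijection from $[0,2\pi]$ to $[0,1]$ with positive derivative. Its inverse $\kappa$ therefore extends holomorphically to a neighbourhood of $[0,1]$. The Gaussian distribution function $\Phi$ is entire, and $|\Phi(t+\ii s)-\Phi(t)|\leq|s|$ for real $s,t$ with $|s|\leq1$. Thus, for some $r\in(0,1)$, the function
\[
\varphi(z)=4\exp\big(\ii\kappa(\Phi(z))\big)
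\]
is holomorphic and bounded for $|\Im z|<3r$. By Cauchy's estimates, its first two derivatives are bounded for $|\Im z|<2r$. As $\kappa(\Phi(Z_1))$ has density $(1+\frac12\cos t)/2\pi$ on $[0,2\pi]$,
\begin{equation}\label{eq:phi}
\E\varphi(Z_1)=1\qquad\text{and}\qquad\E\varphi(Z_1)^j=0\text{ for each }j\geq2.
\end{equation}

Let $c_j=n^j/(n)_j$. The polynomial $\sum_{j\leq n}\binom njc_jt^j=\sum_{j\leq n}(nt)^j/j!$ has no zero with $|t|\leq1/5$. Indeed, for such $t$ it differs from $\exp(nt)$ by at most $5^{-n}\exp(n)<\exp(-n/5)\leq|\exp(nt)|$. Applying Theorem~\ref{thm:szego} to the reversed polynomial, we can write
\[
\sum_{j=0}^n\binom njc_j^2t^{n-j}=\prod_{u=1}^n(t+\alpha_u),\qquad\text{with }|\alpha_u|\leq25.
\]
Now define
\[
\zeta(z)=\frac1n\sum_{u=1}^n\alpha_u\varphi(z_{2n+u})\qquad\text{and}\qquad x_v(z)=\zeta(z)\,\varphi(z_{n+v})\exp(\ii z_v+1/2).
\]
The $j$th elementary symmetric function of the $\alpha_u$ is $\binom njc_j^2$. Hence \eqref{eq:phi} gives $\E\zeta(Z)^j=n^{-j}j!\binom njc_j^2=c_j$ for $j\leq n$. Since $\E\exp(\ii Z_v+1/2)=1$, \ref{B1} follows from \eqref{eq:phi} and independence.

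Boundedness and \ref{B2} are immediate. For \ref{B3}, note that the first and second derivatives of $\zeta$ are $O(1/n)$, that its mixed second derivatives vanish, and that the remaining factor of $x_v$ depends only on $z_v$ and $z_{n+v}$.
\end{proof}

\subsection{Moving the contour}\label{sec:contour}
We need three standard Gaussian inequalities: concentration, the Poincar\'e inequality and the Maurey--Pisier inequality (see~\cite{Ledoux,Pisier}).

\begin{theorem}\label{thm:gauss}
Let $f$ be a real $a$-Lipschitz function of a standard Gaussian vector. For each $t>0$, $f$ exceeds its mean by more than $t$ with probability at most $\exp(-t^2/2a^2)$, and the same holds with a median in place of the mean. If $f$ is $C^1$, then $\operatorname{Var}f\leq\E|\nabla f|^2$ and $\E\exp(f-\E f)\leq\E\exp(2|\nabla f|^2)$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:contour}]
\textbf{Construct the drift.} Let $\cS_j=\{z:\|\Im z\|_\infty<(1+j\tau)r/2\}$. We define $F_j:\cS_j\to\CC^m$ by backwards induction, starting with $F_N=F$. For $z\in\cS_{j-1}$, let $F_{j-1}(z)$ be the unique solution with $\|u\|_\infty\leq r/2$ of
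\[
u=\E F_j(z+\tau u+\sqrt\tau G_j).
\]
If $F_j$ is $C^1$ and $\ell$-Lipschitz with $\ell\leq1/3$, then the right-hand side is a contraction in $u$. Thus $F_{j-1}$ is well defined, $C^1$ and $\ell/(1-\tau\ell)$-Lipschitz. By induction, $F_j$ has Lipschitz constant at most $1/(3+j\tau)\leq1/3$, and $\|F_j\|_\infty\leq\sup\|F\|_\infty$.

For $z\in\cS_{j-1}$, write $z^+=z+\tau F_{j-1}(z)+\sqrt\tau G_j$, so that $F_{j-1}(z)=\E F_j(z^+)$. Let $X_0=0$, $X_j=X_{j-1}^+$ and $X=X_F=X_N$. As $(1+\tau/3)^N\leq3/2$, we have
\[
|X_j(G)-X_j(G')|\leq\tfrac32\sqrt\tau\sum_l|G_l-G_l'|\leq\tfrac32|G-G'|.
\]
Since $X-Z=\tau\sum_jF_{j-1}(X_{j-1})$, \ref{D1} holds. Pointwise convergence passes from $F_j$ to $F_{j-1}$ by bounded convergence and uniform contraction. It then passes to each $X_j$ by the uniform Lipschitz bounds, giving \ref{D2}.

Now suppose that the hypotheses of \ref{D3} hold. We may take $\eta\leq1/4$. For the rest of this proof, $o(1)$ denotes a quantity tending to $0$ as $\eta\to0$, uniformly over $n\geq1/\eta$ and all the other data.

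\medskip\noindent\textbf{Change the contour.} Define $u,u'\in(\CC^m)^N$, as functions of $G$, by $u_j=\sqrt\tau F_{j-1}(X_{j-1})$ and $u_j'=\ii\sqrt\tau h(X)$. Let $q=u+u'$, which is bounded and has bounded derivative. Note that $\sqrt\tau\sum_j(G_j+q_j)=X+\ii h(X)$. We claim that
\begin{equation}\label{eq:contour}
\E g(Z)=\E\Big[g(X+\ii h(X))\exp\big(-G\cdot q-\tfrac12q\cdot q\big)\det(I+\nabla q)\Big].
\end{equation}
To see this, replace $q$ by $s\Re q+t\Im q$ on the right-hand side, including in the argument $\sqrt\tau\sum_j(G_j+q_j)$ of $g$. The result is holomorphic in $(s,t)$ on a convex neighbourhood in $\CC^2$ of the segment from $(0,0)$ to $(1,\ii)$, since the argument of $g$ stays in $\cT$. For small real $s$ and $t$ it equals $\E g(Z)$, by a real change of variables. It is therefore constant, proving \eqref{eq:contour}.

The matrix $\nabla u$ is strictly block triangular, so $\det(I+\nabla u)=1$. As $u$ is $\frac12$-Lipschitz, $\nabla u$ has norm at most $1/\sqrt2$ on complex vectors, and so $\|(I+\nabla u)^{-1}\|\leq4$. The matrix $\nabla u'$ has norm at most $3/2$. Its rank is at most $b(X)^2$ by \ref{C3}, because a non-negative $C^1$ function has derivative $0$ wherever it vanishes. Thus $|\det(I+\nabla q)|\leq7^{b(X)^2}$. Furthermore, $G\cdot u'$ is purely imaginary, $|u\cdot u'|\leq\|h(X)\|_1/2\leq b(X)^2/2$, and $|u'\cdot u'|\leq b(X)^2$. By \ref{C4}, we can therefore write \eqref{eq:contour} as
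\begin{equation}\label{eq:contour2}
\E g(Z)=\E\Big[J\exp\big(L(X)-G\cdot u-\tfrac12u\cdot u\big)\Big],
\end{equation}
where $|J|\leq2\exp(3b(X)^2)$ always, and $|J-1|\leq\eta$ when $b(X)<1$. Since $b(X)$ is a $\frac32\eta$-Lipschitz function of $G$ with median $0$, Theorem~\ref{thm:gauss} gives
\begin{equation}\label{eq:b}
\E\exp(576\,b(X)^2)=1+o(1).
\end{equation}

\medskip\noindent\textbf{Write the exponent as a martingale.} Let $L_N=L$ and $b_N=b$, and define
\[
L_{j-1}(z)=\E L_j(z^+)-\tfrac\tau2F_{j-1}(z)\cdot F_{j-1}(z),\qquad b_{j-1}(z)=\E b_j(z^+).
\]
Each $b_j$ is $\frac32\eta$-Lipschitz. We claim that
\begin{equation}\label{eq:grad}
|\partial_\xi L_j(z)-F_j(z)\cdot\xi|\leq(1+\tau/3)^{N-j}b_j(z)|\xi|.
\end{equation}
For $j=N$, this is \ref{C2}. For the inductive step, let $\xi'=\xi+\tau\partial_\xi F_{j-1}(z)$. This vector is not random, and $|\xi'|\leq(1+\tau/3)|\xi|$. The step follows from
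\[
\partial_\xi L_{j-1}(z)-F_{j-1}(z)\cdot\xi=\E\,\partial_{\xi'}L_j(z^+)-F_{j-1}(z)\cdot\xi'=\E\big[\partial_{\xi'}L_j(z^+)-F_j(z^+)\cdot\xi'\big].
\]

The exponent in \eqref{eq:contour2} is $L_0(0)+M$, where $M=\sum_jM_j$ and
\[
M_j=L_j(X_j)-L_{j-1}(X_{j-1})-G_j\cdot u_j-\tfrac12u_j\cdot u_j.
\]
Condition on $G_1,\dots,G_{j-1}$. Then $M_j$ has mean $0$. Let $\beta_j=b_{j-1}(X_{j-1})$, which is the conditional mean of both $b_j(X_j)$ and $b(X)$. An $a$-Lipschitz function of $G_j$ is within $a(|G_j|+\sqrt m)$ of its mean. Applying this to $b_j(X_j)$ and $F_j(X_j)$, and using \eqref{eq:grad}, the derivative of $M_j$ with respect to $G_j$ in any real unit direction has modulus at most
\[
\sqrt\tau\Big(\tfrac32b_j(X_j)+|F_j(X_j)-F_{j-1}(X_{j-1})|\Big)\leq\tfrac32\sqrt\tau\beta_j+\tau(|G_j|+\sqrt m).
\]
By Theorem~\ref{thm:gauss}, for each complex $s$ with $|s|\leq8$,
\[
\E\big[\exp(\Re(sM_j))\mid G_1,\dots,G_{j-1}\big]\leq\exp\big(576\tau\beta_j^2+O(\tau^2m)\big).
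\]
Hence, with $B=576\tau\sum_j\beta_j^2$, we have $\E\exp(\Re(sM)-B)\leq\exp(O(1/m))$. Jensen's inequality and \eqref{eq:b} give $\E\exp(B)\leq1+o(1)$. By the Cauchy--Schwarz inequality, then,
\[
\E\exp(\Re(sM))\leq1+o(1)\qquad\text{whenever }|s|\leq4.
\]

Taking $s=\pm1,\pm\ii$ shows that $\cosh(\Re M)$ and $\cosh(\Im M)$ have mean $1+o(1)$, so $M\to0$ in probability. By \eqref{eq:b}, $J\to1$ in probability. Taking $s=4$ and using \eqref{eq:b} again, $J\exp(M)$ has bounded second moment. Thus $\E[J\exp(M)]=1+o(1)$, and \eqref{eq:contour2} gives $\E g(Z)=(1+o(1))\exp(L_0(0))$. As $|L_0(0)|\leq\sup|L|+\sup|F|^2$, \ref{D3} holds when $\eta$ is sufficiently small.
\end{proof}

\subsection{An algebra for the messages}\label{sec:alg}
For the rest of Section~\ref{sec:main}, we work in the setting of Lemma~\ref{lem:model}. Each host vertex will carry a message for every edge of $H$, and we must control all these messages together. We do this with a Hilbert space norm which dominates their maximum.

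\begin{lemma}\label{lem:alg}
Let $E$ be a non-empty finite set, let $S_1,\dots,S_q$ be linear maps on $\CC^E$ which do not increase $\|\cdot\|_\infty$, and let $K=\sqrt{2q+4}$. There is a subspace $\cB\subset\CC^E$ which contains the constant function $1$ and is closed under pointwise products and the maps $S_i$, and an inner product on $\cB$, such that the following hold. We have $\|f\|_\infty\leq\|f\|$ for all $f\in\cB$, and $\|1\|\leq K$. The maps $S_i$, and the multiplication map from the Hilbert space $\cB\otimes\cB$ to $\cB$, have norm at most $K$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the set of formal expressions built from the symbol $1$, the unary symbols $S_1,\dots,S_q$ and a binary product symbol. Writing expressions in prefix notation shows that at most $(q+2)^s$ of them have $s$ symbols. Each $\rho\in\Sigma$, with $|\rho|$ symbols say, evaluates to a function $f_\rho$ with $\|f_\rho\|_\infty\leq1$. For $a\in\ell^2(\Sigma)$, let
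\[
\pi(a)=\sum_\rho K^{-|\rho|}a_\rho f_\rho.
\]
As $\sum_\rho K^{-2|\rho|}\leq\sum_{s\geq1}2^{-s}=1$, we have $\|\pi(a)\|_\infty\leq|a|$. Let $\cB$ be the image of $\pi$, with the inner product obtained by identifying it with $(\ker\pi)^\perp$.

The one-symbol expression shows that $\|1\|\leq K$. The map $\rho\mapsto S_i\rho$, and the map sending a pair of expressions to their formal product, are injective and add one symbol. They induce isometries $\iota_i:\ell^2(\Sigma)\to\ell^2(\Sigma)$ and $\iota:\ell^2(\Sigma)\otimes\ell^2(\Sigma)\to\ell^2(\Sigma)$ with $S_i\pi(a)=K\pi(\iota_ia)$ and $\pi(a)\pi(a')=K\pi(\iota(a\otimes a'))$. The remaining assertions follow.
\end{proof}

For each $e\in E(H)$ and $i\in[k]$, list the other edges of $H$ through the $i$th vertex $a$ of $e$. For $j\in[k]$, $l\in[\Delta-1]$ and $f\in\CC^{E(H)}$, let $(S_{ijl}f)(e)=f(e')$ if the list has an $l$th edge $e'$ and $a$ is the $j$th vertex of $e'$. Otherwise, let $(S_{ijl}f)(e)=0$. Let $\cB$ be given by Lemma~\ref{lem:alg} for the maps $S_{ijl}$, noting that $K=O(1)$. We regard scalars as constant functions in $\cB$.

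For a matrix $A$ with entries in a Hilbert space, let
\[
\|A\|_c=\max_{|\xi|\leq1}\Big(\sum_u\Big\|\sum_vA_{uv}\xi_v\Big\|^2\Big)^{1/2}\qquad\text{and}\qquad\|A\|_*=\max\{\|A\|_c,\|A^{\mathsf T}\|_c\},
\]
where $\xi$ is a complex scalar vector. For a scalar matrix, $\|A\|_*$ is the operator norm. For a single row or column, it is $(\sum\|A_{uv}\|^2)^{1/2}$. We will use four further facts.
\begin{enumerate}[label=\textbf{E\arabic*}]
\item If the row and column sums of $(\|A_{uv}\|)$ are at most $a$, then $\|A\|_*\leq a$.\label{E1}
\item Applying one linear map of norm $a$ to every entry multiplies $\|A\|_*$ by at most $a$.\label{E2}
\item If $\ell_u$ are real-valued, real-linear functionals of norm at most $1$, then $\|(\ell_u(A_{uv}))\|_*\leq\|A\|_*$.\label{E3}
\item For matrices over $\cB$, we have $\|AA'\|_*\leq K\|A\|_*\|A'\|_*$.\label{E4}
\end{enumerate}
Here \ref{E1} is Schur's test, \ref{E2} is immediate, and \ref{E3} follows by testing on real vectors. For \ref{E4}, expanding vectors $f_v\in\cB$ in an orthonormal basis gives $\sum_u\|\sum_vA_{uv}\otimes f_v\|^2\leq\|A\|_c^2\sum_v\|f_v\|^2$. Taking $f=A'\xi$ and multiplying bounds $\|AA'\|_c$. The same argument bounds the transpose, as $\cB$ is commutative.

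Let $\Theta$ be the compact convex set of functions $\theta:[n]^k\to\cB$ with $\|\theta(\bv)\|\leq\gamma$ for all $\bv$. For $\theta\in\Theta$, let
\[
Q(\bv)=P(\bv)(1+\theta(\bv))-n^{1-k}\in\cB.
\]
Evaluating at an edge $e$ gives scalar functions $\theta_e$ and $Q_e$, with $|\theta_e|\leq\gamma$ and $U_e=n^{k-1}Q_e$. We now convert \ref{A3} into a bound on operators. The scalar case is a weak converse to the expander mixing lemma, in the spirit of Bilu and Linial~\cite{BL}.

\begin{lemma}\label{lem:mix}
Let $\theta\in\Theta$, and let $\omega_1,\dots,\omega_k:[n]\to\cB$ satisfy $\|\omega_l(v)\|=O(1)$. For $i\neq j$, let
\[
A^{ij}_{vu}=\sum_{\bv:\,v_i=v,\,v_j=u}Q(\bv)\prod_{l\neq i,j}\omega_l(v_l).
\]
Then $\|A^{ij}\|_*=O(\gamma)$. If $\theta=0$, then $\|A^{ij}\|_*=O(\lambda^{1/(2k)})$.
\end{lemma}
\begin{proof}
By \ref{A1} and \ref{E1}, the term $P\theta$ contributes $O(\gamma)$, so we may assume that $\theta=0$. For scalar functions $f_l$, $l\neq i,j$, let $M(f)$ be the scalar matrix obtained by using $f_l$ in place of $\omega_l$.

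First suppose that the $f_l$ are indicator functions. By \ref{A1} and \ref{A3}, the sum of $M(f)$ over a rectangle $A\times B$ has modulus at most $\min\{3|A|,3|B|,\lambda(|A|+|B|)\}$. Given non-negative unit vectors $\xi$ and $\xi'$, write $\xi^{\mathsf T}M(f)\xi'$ as the integral over $s,t>0$ of these sums for $A_s=\{\xi>s\}$ and $B_t=\{\xi'>t\}$. Use the first bound when $t<\sqrt\lambda s$, the second when $s<\sqrt\lambda t$, and the third otherwise. Since $\int s|A_s|\,ds=\int t|B_t|\,dt=1/2$, the integral has modulus at most $4\sqrt\lambda$. Splitting into real, imaginary, positive and negative parts, and writing $[0,1]$-valued functions as averages of indicators, we obtain in general that
\begin{equation}\label{eq:scalar}
\|M(f)\|_*=O\Big(\sqrt\lambda\prod_l\|f_l\|_\infty\Big).
\end{equation}

By \ref{E2}, it is enough to prove the lemma with a tensor product in place of $\prod_l\omega_l(v_l)$. Fix an orthonormal basis of $\cB$ and, for each $l$ independently, give its elements independent uniform random signs. Let $f_l(v)$ be the corresponding signed sum of the coordinates of $\omega_l(v)$. The map sending $\bigotimes_l\omega_l(v_l)$ to $\prod_lf_l(v_l)$ is the restriction of a linear isometry into $L^2$. Thus we need to bound $M(f)$ as a matrix with entries in $L^2$.

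Let $R=\lambda^{-1/(2k)}$ and $f_l'=f_l\mathbf 1_{\{|f_l|\leq R\}}$. As $\E|f_l(v)|^4=O(1)$, we have $\|f_l(v)-f_l'(v)\|_{L^2}=O(1/R)$. By independence, $\prod_lf_l(v_l)-\prod_lf_l'(v_l)$ also has $L^2$-norm $O(1/R)$. Hence $\|M(f)-M(f')\|_*=O(1/R)$ by \ref{A1} and \ref{E1}. Applying \eqref{eq:scalar} for each choice of signs gives $\|M(f')\|_*=O(\sqrt\lambda R^{k-2})=O(1/R)$.
\end{proof}

\subsection{Damped messages}\label{sec:mess}
Fix $\theta\in\Theta$ and let $\delta=\gamma^2$. Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and let $\psi(t)=t(1-\chi(t))$.

A \emph{message vector} $w$ has an entry $w_i(v)\in\cB$ for each slot $(i,v)$. Write $\|w(v)\|^2=\sum_i\|w_i(v)\|^2$ and $|w|^2=\sum_v\|w(v)\|^2$. The \emph{truncation} of $w$ is given by
\[
\hat w_i(v)=\chi\big(\|w(v)\|^2/\delta^2\big)\,w_i(v),
\]
so that $\|\hat w(v)\|\leq2\delta$. Given $z\in\cS$ and $w$, let $x=x(z)$ and define
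\begin{gather*}
h_v=\psi(\|w(v)\|^2),\qquad y_v=\exp(-h_v)x_v,\qquad\Pi_i(v)=\prod_{l=1}^{\Delta-1}\Big(1+\sum_{j=1}^kS_{ijl}w_j(v)\Big),\\
s_i=1+\av{y(\Pi_i-1)},\qquad\omega_i(v)=y_v\Pi_i(v)s_i^{-1},\qquad\Psi(z,w)_i(v)=\sum_{\bv:\,v_i=v}Q(\bv)\prod_{j\neq i}\omega_j(v_j).
\end{gather*}
The product of $\exp(-h_v)$ with any fixed polynomial in $\|w(v)\|$ is bounded. Hence $\|y_v\Pi_i(v)\|=O(1)$ and $\|y_v(\Pi_i(v)-1)\|=O(\|w(v)\|)$. There is therefore some $c_0=c_0(k,\Delta)>0$ such that $\|s_i-1\|\leq1/(2K)$ on the convex set $\cW=\{w:|w|\leq c_0\sqrt n\}$. On $\cW$, the geometric series shows that $s_i^{-1}\in\cB$ and $\|s_i^{-1}\|=O(1)$. Thus $\Psi$ is well defined and smooth there, and $\|\omega_i(v)\|=O(1)$.

Note that $\hat w\in\cW$ if $w\in\cW$. We write $\hat\omega$ for the value of $\omega$ at $(z,\hat w)$, and set $w^\circ=\Psi(z,\hat w)$.

\begin{lemma}\label{lem:mess}
For each $z\in\cS$, there is a unique $w=w(z)\in\cW$ with $w=\Psi(z,w)$. It is smooth in $z$ and continuous in $(\theta,z)$, and the following hold.
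\begin{enumerate}[label=\textup{\textbf{F\arabic*}}]
\item $|w|=O(\gamma\sqrt n)$, and $\|w(v)\|=O(1)$ for each $v$.\label{F1}
\item $w$, $\hat w$ and $h$ are $O(\gamma)$-Lipschitz functions of $z$.\label{F2}
\item If $\|w^\circ(v)\|\leq\delta$ for every $v$, then $w=\hat w$.\label{F3}
\item For each slot, the derivative of $z\mapsto w_i^\circ(v)$ has Hilbert--Schmidt norm $O(\sqrt{\lambda/\log n})$.\label{F4}
\item For each slot, $\|\hat\omega_i(v)-x_v\|=O(\delta)$.\label{F5}
\end{enumerate}
\end{lemma}
\begin{proof}
For any $j\neq i$, we have $\Psi_i=A^{ij}\omega_j$. Thus $|\Psi(z,w)|=O(\gamma\sqrt n)$ by Lemma~\ref{lem:mix} and \ref{E4}, and $\Psi(z,\cdot)$ maps $\cW$ into its interior. By \ref{A1}, each entry of $\Psi(z,w)$ has norm $O(1)$.

Suppose that $z$ and $w\in\cW$ depend smoothly on some real parameters. For a function $f$ on $[n]$ depending on these parameters, let $\nabla f$ be its matrix of partial derivatives, with a row for each vertex and a column for each parameter. Let $\|\nabla w\|_*=\max_i\|\nabla w_i\|_*$, and similarly for the other message vectors. We claim that
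\begin{equation}\label{eq:chain}
\|\nabla\hat w\|_*=O(\|\nabla w\|_*),\quad\|\nabla\omega\|_*=O(\|\nabla x\|_*+\|\nabla w\|_*),\quad\|\nabla\Psi\|_*=O(\gamma\|\nabla\omega\|_*).
\end{equation}

By \ref{E3}, the derivative matrix of $v\mapsto\|w(v)\|^2$ is $\operatorname{diag}(\|w(v)\|)R$ for a real matrix $R$ with $\|R\|_*=O(\|\nabla w\|_*)$. Hence $\nabla\hat w_i$ is the sum of $\operatorname{diag}(\chi)\nabla w_i$ and $\operatorname{diag}(\chi'\delta^{-2}\|w(v)\|w_i(v))R$. Both diagonal matrices have entries of norm $O(1)$, which gives the first bound.

Similarly, $\nabla y$ and $\nabla(y\Pi_i)$ are sums of $O(1)$ terms, each a diagonal matrix times one of $\nabla x$, $R$ and $S_{ijl}\nabla w_j$. The diagonal entries are bounded by $\exp(-h_v)$ times a polynomial in $\|w(v)\|$, and so have norm $O(1)$. Regarding $s_i$ as a constant function on $[n]$, we obtain $\nabla s_i$ by multiplying $\nabla(y\Pi_i-y)$ by the matrix with all entries $1/n$. The second bound now follows from the product rule and \ref{E1}--\ref{E4}. The third follows from Lemma~\ref{lem:mix}, since
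\begin{equation}\label{eq:dPsi}
\nabla\Psi_i=\sum_{j\neq i}A^{ij}\nabla\omega_j.
\end{equation}

Applying \eqref{eq:chain} along line segments shows that $\Psi(z,\cdot)$ is $O(\gamma)$-Lipschitz, and that truncation is $O(1)$-Lipschitz. The contraction mapping theorem and the implicit function theorem give $w(z)$ with the stated regularity, and \ref{F1} holds.

Now take the parameters to be the $2m$ real coordinates of $z$. By \ref{B3}, $\|\nabla x\|_*=O(1)$. Thus \eqref{eq:chain} gives $\|\nabla w\|_*=O(\gamma)(1+\|\nabla w\|_*)$, so that $\|\nabla w\|_*=O(\gamma)$. With \ref{F1} and \eqref{eq:chain}, this proves \ref{F2}.

Under the hypothesis of \ref{F3}, $w^\circ$ is its own truncation. Hence
\[
|w-\hat w|=O(|w-w^\circ|)=O(|\Psi(z,w)-\Psi(z,\hat w)|)=O(\gamma)|w-\hat w|,
\]
which forces $w=\hat w$.

For \ref{F4}, use \eqref{eq:dPsi} at $(z,\hat w)$. By \ref{A1} and \ref{A2}, the norms of the entries in row $v$ of $A^{ij}$ have sum $O(1)$ and maximum $O(\lambda/\log n)$. This row therefore has norm $O(\sqrt{\lambda/\log n})$. As $\|\nabla\hat\omega\|_*=O(1)$ by \eqref{eq:chain}, \ref{E4} gives \ref{F4}.

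Finally, at $(z,\hat w)$ there is no damping, and both $\Pi_i(v)$ and $s_i$ are within $O(\delta)$ of $1$. This gives \ref{F5}.
\end{proof}

\subsection{The Bethe approximation}\label{sec:bethe}
We now build a model for $g=\Xi\circ x$, for each $\theta\in\Theta$. All quantities are evaluated at the fixed point $w(z)$. If $a$ is the $i$th vertex of $e\in E(H)$, write $w_{ea}$, $\Pi_{ea}$, $s_{ea}$ and $\omega_{ea}$ for the values of $w_i$, $\Pi_i$, $s_i$ and $\omega_i$ at $e$. By the choice of the maps $S_{ijl}$, we have $\Pi_{ea}=\prod_{e'\ni a,\,e'\neq e}(1+w_{e'a})$. Define
\[
\Pi_a=\prod_{e\ni a}(1+w_{ea}),\qquad s_a=1+\av{y(\Pi_a-1)},\qquad s_e=1+\frac1n\sum_{\bv}Q_e(\bv)\prod_{i=1}^k\omega_{ea_i}(v_i),
\]
where $e=(a_1,\dots,a_k)$ in the last formula. For each $a\in e$, the fixed point equation gives
\begin{equation}\label{eq:s}
s_e=1+\av{\omega_{ea}w_{ea}}\qquad\text{and}\qquad s_a=s_{ea}s_e.
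\end{equation}
By \ref{F1}, each of $s_a$, $s_e$ and $s_{ea}$ is $1+O(\gamma)$. Let $\hat\Pi_a=\prod_{e\ni a}(1+\hat w_{ea})$, and set
\[
f_v=\frac1n\sum_{a\in V(H)}\frac{\Pi_a(v)-1}{s_a},\qquad\hat f_v=\frac1n\sum_{a\in V(H)}\frac{\hat\Pi_a(v)-1}{s_a}.
\]
Extend $h$ by $2n$ zero coordinates. Using principal logarithms and a large constant $C_1=C_1(k,\Delta)$, let
\[
L=\sum_a\log s_a-(k-1)\sum_e\log s_e,\qquad F=\Big(\sum_v\hat f_v\frac{\partial x_v}{\partial z_j}\Big)_{j\in[m]},\qquad b=C_1|w-\hat w|.
\]

\begin{lemma}\label{lem:bethe}
$(L,F,h,b)$ is an $\eta$-model for $g$, with $|L|=O(\gamma n)$ and $\|F\|_\infty=O(\delta)$.
\end{lemma}
\begin{proof}
The bound on $L$ is clear. As $\hat f_v=O(\delta)$, \ref{B3} gives $\|F\|_\infty=O(\delta)$. By \ref{F2}, $h$ and $b$ are $O(\gamma)$-Lipschitz. Let $Y=\{v:\|w(v)\|>1\}$. Outside $Y$, both $h_v$ and its derivative vanish. On $Y$, we have $\hat w(v)=0$ and $h_v=O(1)$. Thus $|Y|\leq|w-\hat w|^2$, and \ref{C3} holds.

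\medskip\noindent\textbf{\ref{C1}:} Let a dot denote the derivative in a unit direction $\xi\in\CC^m$. By \ref{B3} and \ref{F2}, we have $|\dot x|,|\dot y|=O(1)$ and $\dot s_a=O(n^{-1/2})$. Thus the derivative of $\hat f_v$ is $O(\|\partial_\xi\hat w(v)\|+\delta n^{-1/2})$, and $\hat f$ is $O(\gamma)$-Lipschitz. By both parts of \ref{B3}, $F$ is $O(\gamma)$-Lipschitz.

\medskip\noindent\textbf{\ref{C2}:} By \eqref{eq:s},
\[
\frac{\dot s_a}{s_a}=\frac{\av{\dot y(\Pi_a-1)}}{s_a}+\sum_{e\ni a}\frac{\av{\omega_{ea}\dot w_{ea}}}{s_e}.
\]
The product rule expresses $\dot s_e$ as a sum of $k$ terms, one for each vertex of $e$. By the fixed point equation, $\av{\omega_{ea}\dot w_{ea}}$ is the sum of those for the vertices other than $a$. Hence $\sum_{a\in e}\av{\omega_{ea}\dot w_{ea}}=(k-1)\dot s_e$, and so $\dot L=\sum_vf_v\dot y_v$. Therefore,
\[
\dot L-F\cdot\xi=\sum_v(f_v-\hat f_v)\dot x_v+\sum_{v\in Y}f_v(\dot y_v-\dot x_v).
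\]
By \ref{F1}, $f_v=O(1)$ and $f_v-\hat f_v=O(\|w(v)-\hat w(v)\|)$. Both sums are thus $O(|w-\hat w|)$ by the Cauchy--Schwarz inequality, which proves \ref{C2}.

\medskip\noindent\textbf{\ref{C4}:} By \ref{B2}, $g(z+\ii h)=\Xi(y)$. Add a point $*$ to $[n]$, and let $\mathcal F$ be the space of functions on $[n]\cup\{*\}$ with $\|f\|^2=\av{|f|^2}+|f(*)|^2$. Extend $w_{ea}$ and $U_e$ by $0$ whenever an argument is $*$, so that $\Pi_{ea}(*)=1$. Let
\[
\nu(f)=\av{yf}+(1-\av y)f(*),
\]
noting that $\nu(1)=1$. Regard $1+U_e$ as an element of $\mathcal F^{\otimes k}$, with one factor for each incidence $ea$. To each $a\in V(H)$, associate the multilinear form $(f_e)_{e\ni a}\mapsto\nu(\prod_ef_e)$. Applying all these forms to $\bigotimes_e(1+U_e)$ and expanding the product gives exactly $\Xi(y)$, by \eqref{eq:Xi}.

Let $\mu_{ea}=1+w_{ea}$ and $\rho_{ea}(f)=\nu(\Pi_{ea}f)/s_{ea}$. Then $\rho_{ea}(1)=1$, and $\rho_{ea}(f)=\av{\omega_{ea}f}$ if $f(*)=0$. In particular, $\rho_{ea}(\mu_{ea})=s_e$. We have the following two identities, the first being the fixed point equation.
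\begin{itemize}
\item Applying $\rho_{ea'}$ to $1+U_e$ for every $a'\in e$ other than $a$ leaves $\mu_{ea}$.
\item Inserting $\mu_{e'a}$ into the form at $a$ for every $e'\ni a$ other than $e$ leaves $s_{ea}\rho_{ea}$.
\end{itemize}

At each incidence, write the identity map of $\mathcal F$ as $R_{ea}+R_{ea}'$, where $R_{ea}f=\rho_{ea}(f)\mu_{ea}/s_e$. Note that $R'_{ea}\mu_{ea}=0$, $\rho_{ea}R_{ea}'=0$ and $\|R_{ea}'\|=O(1)$. This expands $\Xi(y)$ as a sum over subgraphs of the incidence graph, which record where $R'$ is chosen. By the two identities, a subgraph with a vertex of degree $1$ contributes $0$. As $H\in\cH_k(n,\Delta,\eps)$, the remaining subgraphs are the unions of cycles, and these cycles are disjoint. The empty subgraph contributes $\prod_as_a\prod_es_e^{1-k}=\exp(L)$. Since each $R_{ea}$ has rank one, the other terms factorise, and
\[
\Xi(y)=\exp(L)\prod_C(1+T_C),
\]
where $C$ ranges over the cycles. If $C$ passes through $\ell$ edges of $H$, then $T_C$ is a trace of a product of $2\ell$ matrices of order $n+1$, multiplied by $O(\ell)$ scalars of the form $1+O(\gamma)$.

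We bound these matrices in the orthonormal basis of $\mathcal F$ formed by $\mathbf 1_*$ and the functions $\sqrt n\mathbf 1_v$. A vertex $a$ of $H$ on $C$ gives the form $(f,f')\mapsto\nu(ff'\prod\mu_{ea})$, with the product over its incidences off $C$. Its matrix is diagonal with entries $O(1)$. An edge $e$ of $H$ on $C$, entered and left through its $i$th and $j$th vertices $a$ and $a'$, gives
\[
(R'_{ea}\otimes R'_{ea'})(1\otimes1+nA^{ij}_e),
\]
where $A^{ij}_e$ is the value of $A^{ij}$ at $e$, viewed as a function of two vertices. The matrix of $nA_e^{ij}$ in our basis has norm $O(\gamma)$, by Lemma~\ref{lem:mix}. Also, $R'_{ea}1=-R'_{ea}w_{ea}$ has norm $O(\gamma)$, by \ref{F1}. Each edge on $C$ thus gives a matrix of norm $O(\gamma)$.

As $\ell\geq\eps\log n$ and $\gamma\ll\eps$, we get $|T_C|\leq(n+1)O(\gamma)^\ell\leq n^{-2}$. There are at most $n$ cycles, so $\Xi(y)=(1+O(1/n))\exp(L)$, which proves \ref{C4}.
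\end{proof}

\subsection{Tuning the weights}\label{sec:tune}
It remains to choose $\theta$. The next lemma lets us adjust a small set of slots almost independently of each other.

\begin{lemma}\label{lem:own}
Let $\alpha\in(0,1)$ and $\beta=\alpha/(4k^3)$. Suppose that $P:[n]^k\to[0,\infty)$ satisfies \ref{A3} with $\lambda\leq\beta$, and let $S$ be a set of at most $\beta n$ slots. Then we can give some of the tuples an \emph{owner}, which is a slot of $S$ contained in that tuple, so that the following hold.
\begin{itemize}
\item For each $t\in S$, the tuples containing $t$ but not owned by $t$ have total weight at most $\alpha$.
\item For each slot $t\notin S$, the owned tuples containing $t$ have total weight at most $\alpha$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $S\neq\emptyset$. By \ref{A3}, if $T$ is a non-empty set of at most $2\beta n$ slots, then the tuples containing at least two slots of $T$ have total weight at most
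\begin{equation}\label{eq:two}
\binom k2\Big(\lambda+\frac{|T|}n\Big)|T|<\frac{\alpha|T|}{2k}.
\end{equation}
Start with $T=S$. While there is a slot $t\notin T$ for which the tuples containing $t$ and meeting $T$ have weight more than $\alpha$, add $t$ to $T$. Each tuple is counted in at most $k$ additions, so $|S|$ additions would contradict \eqref{eq:two}. The process therefore stops with $|T|<2|S|$.

By \eqref{eq:two} and averaging, each non-empty $T'\subset T$ has a slot $t$ for which the tuples containing $t$ and another slot of $T'$ have weight at most $\alpha$. We can thus order $T$ so that, for each $t\in T$, the tuples containing $t$ and an earlier slot have weight at most $\alpha$. For each tuple meeting $T$, take its earliest slot in $T$, and make this its owner if it lies in $S$. The required bound follows from the ordering for slots in $T$, and from the stopping rule for the other slots.
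\end{proof}

We use Kakutani's theorem in the following form. If $\Gamma$ assigns to each point of a non-empty compact convex set $\Theta$ in a Euclidean space a non-empty convex subset of $\Theta$, and $\Gamma$ has closed graph, then $\theta\in\Gamma(\theta)$ for some $\theta$.

\begin{proof}[Proof of Lemma~\ref{lem:model}]
For each $\theta\in\Theta$, take the model from Lemma~\ref{lem:bethe}, and evaluate all messages at $z=X_F$. By \ref{F3}, it suffices to find $\theta$ such that, with probability at least $1/2$, we have $\|w_i^\circ(v)\|\leq\delta/k$ for every slot.

Define
\[
\pi_i(\bv)=\E\prod_{j\neq i}\hat\omega_j(v_j)\qquad\text{and}\qquad a^\theta(i,v)=\sum_{\bv:\,v_i=v}\big(P(\bv)-n^{1-k}\big)\pi_i(\bv).
\]
These are continuous in $\theta$, by Lemma~\ref{lem:mess}, \ref{D2} and bounded convergence. By \ref{D1} and \ref{B3}, we have $x_v(X_F)=x_v(Z)+O(\delta)$. Thus \ref{F5} and \ref{B1} give $\|\pi_i(\bv)-1\|=O(\delta)$ when $\bv$ has distinct entries, while $\|\pi_i(\bv)\|=O(1)$ always. Using \ref{A1}, it follows that $\|a^\theta(i,v)\|=O(\delta)$ and
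\begin{equation}\label{eq:mean}
\Big\|\E w_i^\circ(v)-a^\theta(i,v)-\sum_{\bv:\,v_i=v}P(\bv)\theta(\bv)\Big\|=O(\gamma\delta).
\end{equation}

Let $\Gamma(\theta)$ be the set of $\theta'\in\Theta$ such that, for every slot,
\[
\Big\|a^\theta(i,v)+\sum_{\bv:\,v_i=v}P(\bv)\theta'(\bv)\Big\|\leq\frac\delta{4k}.
\]
This set is convex, and $\Gamma$ has closed graph. To see that $\Gamma(\theta)$ is non-empty, let $S$ be the set of slots $t$ with $\|a^\theta(t)\|>\delta/(8k)$. The last part of Lemma~\ref{lem:mix}, applied to $\hat\omega$, and Jensen's inequality give $\sum_t\|a^\theta(t)\|^2=O(\lambda^{1/k}n)$. Hence $|S|\leq\gamma n/(4k^3)$, and we can apply Lemma~\ref{lem:own} with $\alpha=\gamma$. Set $\theta'(\bv)=-a^\theta(t)$ if $t$ owns $\bv$, and $\theta'(\bv)=0$ if $\bv$ has no owner. Then $\|\theta'(\bv)\|=O(\delta)\leq\gamma$. The norm in the definition of $\Gamma(\theta)$ is $O(\gamma\delta)$ for slots in $S$, and at most $\delta/(8k)+O(\gamma\delta)$ for the others. Thus $\theta'\in\Gamma(\theta)$.

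By Kakutani's theorem, we can choose $\theta\in\Gamma(\theta)$. For each slot, \eqref{eq:mean} then gives $\|\E w_i^\circ(v)\|\leq\delta/(2k)$. By \ref{F4} and \ref{D1}, the derivative of $w_i^\circ(v)$ with respect to $G$ has Hilbert--Schmidt norm at most some $\kappa=O(\sqrt{\lambda/\log n})$. The function $\|w_i^\circ(v)-\E w_i^\circ(v)\|$ is therefore $\kappa$-Lipschitz in $G$. Its mean is at most $\kappa$, by the Poincar\'e inequality applied to each real coordinate in $\cB$. Since $\lambda\ll\delta$, Theorem~\ref{thm:gauss} gives
\[
\P\Big(\|w_i^\circ(v)-\E w_i^\circ(v)\|>\frac\delta{2k}\Big)\leq\exp\Big(-\frac{\delta^2}{32k^2\kappa^2}\Big)\leq n^{-2}.
\]
A union bound over the $kn$ slots completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{thm:digraph}, \ref{thm:random} and~\ref{thm:hyper}}\label{sec:deduce}

\subsection{Proof of Theorems~\ref{thm:digraph} and~\ref{thm:hyper}}
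When $k=2$, Definition~\ref{def:pseud}(ii) holds whenever $d\geq\lambda^{-1}\log n$. Theorem~\ref{thm:digraph} is thus a special case of Theorem~\ref{thm:hyper}, which we prove by reweighting the edges to make the degrees nearly equal.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Take $1/n\ll\lambda\ll\alpha\ll\lambda'\ll\eps,1/k,1/\Delta$. Let $P_0$ give weight $1/d$ to each edge of $D$ and weight $0$ to all other tuples. Then $P_0$ satisfies \ref{A2} and \ref{A3} with parameter $\lambda$. For each slot $t$, let $\deg(t)\in[\eps,1/\eps]$ be the $P_0$-weight of the tuples containing $t$, and let $S=\{t:|\deg(t)-1|>\alpha\}$. Apply \ref{A3} with $A_i=\{v:\deg(i,v)>1+\alpha\}$ or $A_i=\{v:\deg(i,v)<1-\alpha\}$, and all other sets equal to $[n]$. This gives $|S|\leq2k\lambda n/\alpha\leq\alpha^2n$.

Apply Lemma~\ref{lem:own} to $P_0$ and $S$. Let $P(\bv)=P_0(\bv)/\deg(t)$ if $t$ owns $\bv$, and $P(\bv)=P_0(\bv)$ if $\bv$ has no owner. Both $P$ and $|P-P_0|$ are at most $P_0/\eps$. Hence $P$ satisfies \ref{A1} with parameter $2\alpha/\eps$, and \ref{A2} with parameter $\lambda/\eps$.

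For \ref{A3}, let $s=\max\{|A_i|,|A_j|\}$. If $s\geq\alpha n$, then the weight of $A_1\times\dots\times A_k$ has changed by at most $|S|/\eps^2\leq\alpha s/\eps^2$. If $s<\alpha n$, then its $P_0$-weight is at most $(\alpha+\lambda)s$, so its weight has changed by at most $2\alpha s/\eps$. Thus $P$ is a $\lambda'$-pseudorandom weighting.

Apply Theorem~\ref{thm:main} to $P$ with $\eps/2$ in place of $\eps$, and let $p=dn^{1-k}$. Only embeddings of $H$ contribute to the expectation there. Each embedding uses at most $\Delta|S|$ owned tuples, so its product is at most $\eps^{-\Delta|S|}p^{-e(H)}$. The number of embeddings is therefore at least
\[
\exp(-\eps n/2)\,\eps^{\Delta\alpha^2n}\,n!\,p^{e(H)}\geq(1-\eps)^n\,n!\,p^{e(H)}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:random}}\label{sec:random}
We give the argument for every $k\geq2$. Theorem~\ref{thm:random} is the case $k=2$.

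\begin{proof}[Proof of Theorem~\ref{thm:random}]
We may assume that $\eps\leq1/2$. Take $\lambda<1$ from Theorem~\ref{thm:hyper}, let $c=\lambda^2/40$, and let $C$ be large. Include each tuple of $k$ distinct vertices independently with probability $p$, where $d=pn^{k-1}\geq C\log n$. We show that, with high probability, the result is $(d,\eps,\lambda)$-pseudorandom, and remains so after any deletion of at most $cdn$ edges which leaves each slot in at least $\eps d$ edges. Theorem~\ref{thm:hyper} then applies.

By Chernoff's bound, with high probability each slot is in between $d/2$ and $2d$ edges. A binomial variable with mean at most $\mu$ is at least $t$ with probability at most $(3\mu/t)^t$. Taking $\mu=d/n$ and $t=\lambda d/\log n\geq\lambda C$, a given pair of slots violates Definition~\ref{def:pseud}(ii) with probability at most $n^{-3}$. Thus (ii) holds with high probability.

For (iii), let $s=\max\{|A_i|,|A_j|\}$. Suppose first that $1\leq s<\lambda n/10$. The number of edges with $v_i\in A_i$ and $v_j\in A_j$ has mean at most $ds^2/n\leq\lambda ds/10$, so it exceeds $\lambda ds$ with probability at most $(3/10)^{\lambda ds}\leq n^{-4s}$. There are at most $k^2(n+1)^{2s}$ choices of $i$, $j$, $A_i$ and $A_j$. With high probability, then, both terms compared in (iii) lie in $[0,\lambda ds]$ for all such sets, whichever edges are deleted.

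Finally, by Chernoff's bound and a union bound over the $2^{kn}$ choices of sets, with high probability $|e(A_1,\dots,A_k)-p\prod_l|A_l||\leq2cdn$ for all $A_1,\dots,A_k$. After the deletion, the error is at most $3cdn$, which is at most $\lambda ds$ when $s\geq\lambda n/10$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABBW} A.~Alexandru, G.~Ba\c{s}ar, P.~Bedaque and N.~Warrington. Complex paths around the sign problem. \emph{Rev. Mod. Phys.} 94 (2022), 015006.
\bibitem{AKS} N.~Alon, M.~Krivelevich and B.~Sudakov. Embedding nearly-spanning bounded degree trees. \emph{Combinatorica} 27 (2007), 629--644.
\bibitem{BL} Y.~Bilu and N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica} 26 (2006), 495--519.
\bibitem{BJ} D.~Brada\v{c} and O.~Janzer. Hamiltonicity of regular sublinear expanders. arXiv:2605.15043.
\bibitem{CC} M.~Chertkov and V.~Chernyak. Loop series for discrete statistical models on graphs. \emph{J. Stat. Mech.} (2006), P06009.
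\bibitem{CLZ} A.~Cohen Antonir, L.~Lichev and M.~Zhukovskii. Universality in random graphs via optimal linking systems: trees and beyond. arXiv:2608.06358.
\bibitem{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy and B.~Sudakov. Hamiltonicity of expanders: optimal bounds and applications. arXiv:2402.06603.
\bibitem{EMM} S.~Eberhard, F.~Manners and R.~Mrazovi\'c. Transversals in quasirandom latin squares. \emph{Proc. Lond. Math. Soc.} 127 (2023).
\bibitem{FL} A.~Ferber and E.~Long. Packing and counting arbitrary Hamilton cycles in random digraphs. arXiv:1603.03614.
\bibitem{FNNPS} A.~Ferber, R.~Nenadov, A.~Noever, U.~Peter and N.~\v{S}kori\'c. Robust Hamiltonicity of random directed graphs. arXiv:1410.2198.
\bibitem{Frieze} A.~Frieze. An algorithm for finding Hamilton cycles in random directed graphs. \emph{J. Algorithms} 9 (1988), 181--204.
\bibitem{HHM} H.~H\`an, J.~Han and P.~Morris. Factors and loose Hamilton cycles in sparse pseudo-random hypergraphs. arXiv:2001.07254.
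\bibitem{HMMP} J.~Hyde, N.~Morrison, A.~M\"uyesser and M.~Pavez-Sign\'e. Spanning trees in pseudorandom graphs via sorting networks. \emph{Proc. Amer. Math. Soc.} 153 (2025).
\bibitem{JKV} A.~Johansson, J.~Kahn and V.~Vu. Factors in random graphs. \emph{Random Structures Algorithms} 33 (2008), 1--28.
\bibitem{Ledoux} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.
\bibitem{Lehec} J.~Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49 (2013), 885--899.
\bibitem{LMM} J.~Lenz, D.~Mubayi and R.~Mycroft. Hamilton cycles in quasirandom hypergraphs. \emph{Random Structures Algorithms} 49 (2016), 363--378.
\bibitem{Marden} M.~Marden. \emph{Geometry of Polynomials}, second edition. American Mathematical Society, 1966.
\bibitem{McD} C.~McDiarmid. Clutter percolation and random graphs. \emph{Math. Programming Stud.} 13 (1980), 17--25.
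\bibitem{Mtree} R.~Montgomery. Spanning trees in random graphs. \emph{Adv. Math.} 356 (2019), 106793.
\bibitem{Mcyc} R.~Montgomery. Spanning cycles in random directed graphs. arXiv:2103.06751.
\bibitem{Muy} A.~M\"uyesser. Hamiltonicity of mildly pseudorandom regular graphs. arXiv:2609.35766.
\bibitem{OOS} J.~Ortega-Cerd\`a, M.~Ouna\"ies and K.~Seip. The Sidon constant for homogeneous polynomials. arXiv:0903.1455.
\bibitem{Pisier} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986, 167--241.
\bibitem{SW} J.~Sj\"ostrand and W.-M.~Wang. Supersymmetric measures and maximum principles in the complex domain. Exponential decay of Green's functions. \emph{Ann. Sci. \'Ecole Norm. Sup.} 32 (1999), 347--414.
\bibitem{YFW} J.~Yedidia, W.~Freeman and Y.~Weiss. Constructing free-energy approximations and generalized belief propagation algorithms. \emph{IEEE Trans. Inform. Theory} 51 (2005), 2282--2312.
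\end{thebibliography}

\end{document}
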